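\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HFa}{\widehat{HF}}
\newcommand{\ord}{\mathbf o}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\bb}{\mathbf b}
\newcommand{\arcs}{\mathbf a}
\newcommand{\alphas}{\boldsymbol\alpha}
\newcommand{\betas}{\boldsymbol\beta}
\newcommand{\zetas}{\boldsymbol\zeta}
\newcommand{\ProofOf}[1]{\vskip.2cm\noindent{\bf Proof of #1.}}

\title[Reeb orbits and the Heegaard Floer contact invariant]
{Reeb orbits and the order of vanishing of the Heegaard Floer contact invariant}
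\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Ozsv\'ath--Szab\'o invariant of a contact three-manifold is refined by the
spectral order of Kutluhan, Mati\'c, Van Horn-Morris and Wand. We bound the
spectral order from below by the least complexity of a surface bounded by closed
Reeb orbits. We also show that it is infinite for strongly fillable contact
structures, and at most one in the presence of Giroux torsion. Finally, every
non-negative integer is shown to be the spectral order of a closed contact
three-manifold whose Ozsv\'ath--Szab\'o invariant vanishes.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{OS}, Ozsv\'ath and Szab\'o attach a class $c(\xi)\in\HFa(-Y)$ to each
contact structure $\xi$ on a closed, oriented three-manifold $Y$. They prove that
it is zero if $\xi$ is overtwisted and non-zero if $\xi$ is Stein fillable. The
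aim of this paper is to prove quantitative forms of these two theorems, which
continue to carry information when $c(\xi)=0$. The model for such statements is
the algebraic torsion of Latschev and Wendl~\cite{LW} in symplectic field theory.
We start with an account of what is known. Throughout, $Y$ is connected, contact
structures are positive and cooriented, and coefficients lie in $\F=\Z/2\Z$.

The non-vanishing theorem was extended to strongly fillable structures by
Ghiggini~\cite{Ghiggini} and, with twisted coefficients, to weakly fillable ones
by Ozsv\'ath and Szab\'o~\cite{OSgenus}. It does not extend to all tight
structures. Recall that $\xi$ has {\em Giroux torsion} if it contains a copy of
$$\big(T^2\times[0,1],\ \ker(\cos(2\pi t)\,dx-\sin(2\pi t)\,dy)\big).$$
Ghiggini, Honda and Van Horn-Morris~\cite{GHV} showed that this forces $c(\xi)=0$.

To see beyond this vanishing, Kutluhan, Mati\'c, Van Horn-Morris and
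Wand~\cite{KMVW} introduced the {\em spectral order}
$\ord(Y,\xi)\in\Z_{\geq0}\cup\{\infty\}$, adapting a construction from Hutchings'
appendix to~\cite{LW}. Informally, it measures how complicated the holomorphic
curves which cancel the contact class have to be. More precisely, one weights each
curve in the Floer differential by a power of a variable $\hbar$ determined by its
topology. Then one asks for the least $k$ such that $\hbar^k$ times the contact
cycle is a boundary modulo $\hbar^{k+1}$ (see Subsection~\ref{subsec:Order}). The
order is zero for overtwisted structures and infinite for Stein fillable
ones~\cite{KMVW}, and it is finite whenever $c(\xi)=0$ (Lemma~\ref{lemma:Nu}).

The order is a minimum over infinitely many Heegaard diagrams, so lower bounds are
hard to obtain. To our knowledge, no value other than $0$ and $\infty$ has been
established, although examples with $c(\xi)=0$ and positive order are announced
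in~\cite{KMVW}. Our lower bound uses the following quantity.

\begin{defn}
Let $\lambda$ be a contact form, possibly degenerate, on a closed three-manifold.
Consider maps into this manifold of compact, connected, oriented surfaces $G$ with
$b(G)\geq1$ boundary circles, each of which covers a closed Reeb orbit with
positive degree. Let $\kappa(\lambda)$ be the least value of $g(G)+b(G)-1$, or
$\infty$ if there is no such map.
\end{defn}

For example, $\kappa(\lambda)\geq1$ says that no closed Reeb orbit is contractible.

\begin{theorem}
\label{intro:Reeb}
For every contact form $\lambda$ defining $\xi$,
$$\ord(Y,\xi)\geq\kappa(\lambda).$$
The same inequality holds if $\lambda$ is a contact form for the concave boundary
of an exact symplectic cobordism whose convex boundary is $(Y,\xi)$.
\end{theorem}

The same argument gives the next result, which contains the non-vanishing theorems
of~\cite{OS}, \cite{Ghiggini} and~\cite{KMVW}.

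\begin{theorem}
\label{intro:Fillable}
If $(Y,\xi)$ is strongly symplectically fillable, then $\ord(Y,\xi)=\infty$.
\end{theorem}

In the other direction, Juh\'asz and Kang~\cite{JK} extended the order to
manifolds with convex boundary and showed that Giroux torsion implies $\ord\leq2$.
Their computation was corrected by Orbegozo Rodriguez~\cite{Orbegozo}, who
obtained the same bound. The conjectured bound is one (see the discussion in both
papers), and we prove it.

\begin{theorem}
\label{intro:Torsion}
A contact three-manifold with Giroux torsion, closed or with convex boundary, has
spectral order at most one.
\end{theorem}

It is conjectured in~\cite{KMVW} that the order takes infinitely many positive
values on contact structures with $c(\xi)=0$. In fact it takes all of them, and
Theorem~\ref{intro:Reeb} is sharp at each.

\begin{theorem}
\label{intro:Values}
For each integer $k\geq0$ there is a closed contact three-manifold
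$(Y_k,\xi_k=\ker\lambda_k)$ with
$$c(\xi_k)=0\qquad\text{and}\qquad\ord(Y_k,\xi_k)=\kappa(\lambda_k)=k.$$
For $k\geq2$, one can take $Y_k$ to be a rational homology sphere and $\xi_k$ to
be supported by a planar open book.
\end{theorem}

Thus Heegaard Floer theory divides the contact structures with vanishing invariant
into infinitely many levels. Theorems~\ref{intro:Reeb} and~\ref{intro:Values} give
at once:

\begin{cor}
\label{intro:Cobordism}
If $l<k$, there is no exact symplectic cobordism with concave boundary
$(Y_k,\xi_k)$ and convex boundary $(Y_l,\xi_l)$.
\end{cor}

\subsection{Remarks}

Colin, Honda and Tian~\cite{CHT} showed that the vanishing of their
higher-dimensional contact class obstructs Liouville fillings and forces a closed
Reeb orbit to exist. The construction of Section~\ref{sec:NonVanishing} follows
their idea of inserting a filling or a symplectization into the target of the
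Heegaard Floer curves. What we add is control of the topology of these curves,
uniformly over all Heegaard diagrams.

The upper bound in Theorem~\ref{intro:Values} uses a weighted version of Baldwin's
capping-off map~\cite{Baldwin}. Baldwin and Etnyre~\cite{BE} had used that map to
find tight structures with $c(\xi)=0$. Our open books are of the kind described by
Klukas~\cite{Klukas} for binding sums and by Van Horn-Morris~\cite{VHM} for torus
bundles.

\subsection{Relationship with symplectic field theory}

Counterparts of Theorems~\ref{intro:Fillable}--\ref{intro:Values} for algebraic
torsion, and cobordism obstructions like Corollary~\ref{intro:Cobordism} for other
manifolds, appear in~\cite{LW}. We know of no comparison between algebraic torsion
and spectral order, and we do not use the algebraic formalism of symplectic field
theory. For overtwisted $\xi$, Theorem~\ref{intro:Reeb} recovers Hofer's
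contractible orbit~\cite{Hofer}. It is asked in~\cite{KMVW} whether Wendl's planar
$k$-torsion~\cite{Wendl} always implies $\ord\leq k$. We do not settle that
question in general.

\section{Preliminaries}
\label{sec:Prelim}

\subsection{Open books and Heegaard diagrams}
\label{subsec:Diagrams}

Let $(S,\phi)$ be an open book supporting $(Y,\xi)$. The mapping torus is formed by
$(p,1)\sim(\phi(p),0)$, and $R_\gamma$ denotes the right-handed Dehn twist about
$\gamma$. Let $\arcs=\{a_1,\dots,a_N\}$ be disjoint, properly embedded arcs in $S$.
Attach a one-handle to $S$ at the ends of each $a_i$, and call the result $P$. The
arc $a_i$ and the core of its handle form a circle $\alpha_i$. Take a small
translate of $\alpha_i$ meeting it in two points. One of these lies in $S$. The
other, $x_i$, lies in the handle, and there the translate is turned clockwise from
$\alpha_i$. Let $\beta_i$ be the image of the translate under $\phi$.

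We use the Floer complex of $(P,\alphas,\betas)$, in which domains have
multiplicity zero along $\partial P$. For a domain from $\y$ to $\z$, the
$\alpha$-part of the boundary runs from $\y$ to $\z$. Put $\x=\{x_1,\dots,x_N\}$.
If $\arcs$ cuts $S$ into disks, this is the diagram for $-Y$ used in~\cite{HKM}
and~\cite{KMVW}, with neighborhoods of the basepoints removed, and $\x$ represents
the contact class. For general $\arcs$, it is the diagram of the partial open book
obtained by restricting $\phi$ to a neighborhood of $\arcs$, and $\x$ represents
the sutured contact class~\cite{HKMsutured}.

Of the four sectors at $x_i$, the two wide ones abut $\partial P$. The
multiplicities of a domain from $\y$ to $\z$ in the two thin ones therefore add up to
\begin{equation}
\label{eq:Corner}
\#(\z\cap\{x_i\})-\#(\y\cap\{x_i\}).
\end{equation}
So if the domain is non-negative and $x_i\in\y$, then $x_i\in\z$, and neither
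$\alpha_i$ nor $\beta_i$ occurs in its boundary. It follows that the diagram is
admissible, and that no non-trivial holomorphic curve starts at $\x$. It also
follows that the complex of a subcollection of $\arcs$ becomes a subcomplex when
the missing $x_i$ are added to each generator.

\subsection{The spectral order}
\label{subsec:Order}

We use Lipshitz's cylindrical formulation~\cite{Lipshitz}, in which the
differential counts embedded curves of index one in $P\times[0,1]\times\R$. For a
curve $u$ from $\y$ to $\z$ with source $F$ and domain $D$, put
$\delta(u)=N-\chi(F)$. This number is additive under gluing. By~\cite{Lipshitz},
$$\delta(u)=\mu(D)-2e(D),\qquad\mu(D)=e(D)+n_\y(D)+n_\z(D),$$
where $e$ is the Euler measure and $n_\y$ is the point measure. A generator $\y$
determines a permutation of $\{1,\dots,N\}$. Let $|\y|$ be its number of cycles.
Then
$$J_+(u)=\delta(u)+|\y|-|\z|$$
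is a non-negative even integer~\cite{KMVW}. Let $\partial$ be the
$\F[\hbar]$-linear differential which counts $u$ with weight $\hbar^{J_+(u)/2}$.
Setting $\hbar=1$ recovers the usual differential. The inclusions of subcomplexes
described above preserve $J_+$.

Let $o(S,\phi,\arcs)$ be the least $k$ for which some chain $\bb$ satisfies
$$\partial\bb\equiv\hbar^k\x\pmod{\hbar^{k+1}},$$
or $\infty$ if there is none. On expanding $\bb$ in powers of $\hbar$, this becomes
the condition that $\x$ vanish on page $k+1$ of the spectral sequence
of~\cite{KMVW}; compare~\cite[Section~2]{JK}. When $\arcs$ cuts $S$ into disks,
$o(S,\phi,\arcs)$ is independent of the almost-complex structure and is unchanged
by isotopies of $\phi$~\cite[Section~3]{KMVW}. The spectral order $\ord(Y,\xi)$ is
its minimum over all supporting open books and all such $\arcs$.

For manifolds with convex boundary one minimizes over partial open books instead.
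We need the following result of Juh\'asz and Kang~\cite{JK}: if $M$ is a
codimension zero submanifold with convex boundary in the interior of $(Y,\xi)$, then
\begin{equation}
\label{eq:JK}
\ord(Y,\xi)\leq\ord(M,\xi|_M).
\end{equation}

If there is a domain $D$ from $\y$ to $\x$, define
$$\nu(\y)=2\big(n_\y(D)+n_\x(D)\big)+|\y|-N.$$
This does not depend on $D$. Indeed, $\mu-e$ is additive, and on a periodic domain
based at $\x$ it equals $2n_\x$, which vanishes by~\eqref{eq:Corner}. By the same
additivity, any domain $D$ from $\y$ to $\z$ satisfies
\begin{equation}
\label{eq:Nu}
\nu(\y)-\nu(\z)=2\big(n_\y(D)+n_\z(D)\big)+|\y|-|\z|.
\end{equation}
For a curve of index one, the right side is $J_++1$.

\begin{lemma}
\label{lemma:Nu}
Suppose that $\x$ is a boundary at $\hbar=1$, and that $k\geq0$ is such that every
odd value of $\nu$ is at most $2k+1$. Then $o(S,\phi,\arcs)\leq k$. In particular,
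$c(\xi)=0$ implies $\ord(Y,\xi)<\infty$.
\end{lemma}

\begin{proof}
The differential changes the parity of $\nu$, and $\nu(\x)=0$. So at $\hbar=1$,
$\x$ is the boundary of a sum $\sum\y_j$ with each $\nu(\y_j)$ odd. Put
$\bb=\sum\hbar^{k-(\nu(\y_j)-1)/2}\y_j$. Every contribution to the coefficient of
$\z$ in $\partial\bb$ carries the same power $\hbar^{k-\nu(\z)/2}$. Hence
$\partial\bb=\hbar^k\x$.
\end{proof}

When $c_1(\xi)$ is torsion, the last assertion is~\cite[Lemma~2]{KMVWcomputing}.

\subsection{Products of disjoint Dehn twists}

Let $S$ be planar. Let $\gamma_j$ be disjoint circles which cut $S$ into pieces,
each containing a component of $\partial S$. Consider a monodromy
$$\phi=\prod_jR_{\gamma_j}^{-m_j}\cdot\prod_{C\subset\partial S}R_C^{n_C},
\qquad m_j\geq0,\quad n_C\geq1.$$
Then $Y$ is made of a thickened torus for each $\gamma_j$ and a Seifert fibered
space for each piece $S'$. The latter is obtained from $S'\times S^1$ by Dehn
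filling along the slopes $f-n_CC$. Here $f$ is the class of the circle factor, and
$C$ runs over the components of $\partial S$ in $S'$, with the boundary orientation.

\begin{lemma}
\label{lemma:Model}
The open book $(S,\phi)$ supports a contact form $\lambda$ with the following
properties.
\begin{enumerate}
\item On each Seifert piece, the Reeb flow is the circle action.
\item Orient $\gamma=\gamma_j$ as the boundary of an adjacent piece, with fiber $f$.
The fiber on the other side is $f'=f+m_j\gamma$. On the thickened torus, $\lambda$
is $T^2$-invariant and positive on $f$ and $f'$. The Reeb field is tangent to the
tori, in the directions $f+\rho\gamma$ with $0\leq\rho\leq m_j$. On the middle
torus $T_j$, the curve $\gamma_j$ is Legendrian.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a one-form $\sigma$ on $S$ with $d\sigma>0$, equal to $s\,d\vartheta$ in
annular coordinates around each $\gamma_j=\{s=0\}$, and of the form
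$A(s)\,d\vartheta$ near $\partial S$. Stokes' theorem gives no obstruction, since
every piece meets $\partial S$. Represent $\prod R_{\gamma_j}^{-m_j}$ by
$\phi_0(s,\vartheta)=(s,\vartheta+\rho(s))$ on the annuli, where $\vartheta\in\R/\Z$
and $\rho$ increases from $0$ to $m_j$. The $\gamma_j$ separate, so
$\phi_0^*\sigma-\sigma=d\tau$ for a function $\tau$ which is locally constant off
the annuli. Take $\tau$ large and positive.

The form $dt+\sigma$ descends to the quotient of $S\times\R$ by
$(p,t)\sim(\phi_0(p),t-\tau(p))$, and its Reeb field is $\partial_t$. Over an
annulus, the substitution $t=\tau t'$, $\vartheta=\vartheta'-\rho t'$ turns it into
$(\tau-s\rho)\,dt'+s\,d\vartheta'$. This gives~(2). At a boundary component $C$,
lengthen the collar, keeping $A'>0$, until $A=\tau/n_C$. The form then vanishes on
the circles of slope $f-n_CC$, and we collapse these circles. This adds the twist
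$R_C^{n_C}$ and makes the binding a positive Reeb orbit. It gives~(1).
\end{proof}

\subsection{Arcs on a cylinder with holes}
\label{subsec:Cylinder}

Both of our upper bounds use one picture. In the cylinder $\R\times\R/\Z$, with the
first coordinate increasing to the east, remove small disks centered at some
consecutive points $(j,0)$, $j\in\Z$. Call the resulting boundary circles $H_j$. Let
$\gamma_j=\{j-\frac12\}\times\R/\Z$, oriented upward. Suppose that the monodromy on
this cylinder is $\prod R_{H_j}\prod R_{\gamma_j}^{-m_j}$.

Let $a$ be a straight arc of integer slope $s$ from $H_{j-1}$ to $H_j$, where
$m_j\geq1$. After an isotopy of the monodromy, the corresponding curve $\beta$ runs
as follows. It leaves $H_{j-1}$ next to $a$ and spirals outward and clockwise,
through less than a full turn, until it reaches the ray of direction $(1,s+m_j)$. It
follows that ray toward $H_j$, and finishes with a copy of the first spiral rotated
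by $\pi$. When several curves spiral around one hole, the one which has turned least
is innermost.

If $m_j=2$, then $\alpha\cap\beta$ consists of the point $x$ in the handle and the
midpoint $h$ of $a$. The halves of $\alpha$ and $\beta$ adjacent to $H_{j-1}$ form
the {\em western loop} of $a$, which goes once around the cylinder and passes west of
$H_{j-1}$. The region to its west has convex corners at $h$ and $x$, as for a domain
from $h$ to $x$. The other halves form the {\em eastern loop}, which has the
symmetric properties. The region between the two loops abuts $\partial P$.

\section{Non-vanishing results}
\label{sec:NonVanishing}

We prove Theorems~\ref{intro:Reeb} and~\ref{intro:Fillable} together. Let $W$ be
either an exact cobordism from $(Y_-,\ker\lambda)$ to $(Y,\xi)$, possibly the trivial
one, or a strong filling of $(Y,\xi)$. Fix an integer $k\geq1$, with
$k\leq\kappa(\lambda)$ in the first case. Fix any supporting open book $(S,\phi)$, and
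any collection $\arcs$ cutting $S$ into disks. We will construct an
$\F[\hbar]$-linear map $\epsilon$ from the Floer complex to $\F[\hbar]/\hbar^k$ with
$\epsilon\circ\partial=0$ and $\epsilon(\x)=1$.

\subsection{The target}

Choose $\sigma$ on $S$ with $d\sigma>0$ and $\sigma=e^sd\vartheta$ on a collar
$[-1,0]\times\partial S$. By Moser's argument we may assume that $\phi$ preserves
$d\sigma$ and is the identity on the collar. After composing with a symplectic
isotopy of suitable flux, we have $\phi^*\sigma-\sigma=d\tau$ with $\tau=0$ on the
collar. Extend $\sigma$ over $P$ with $d\sigma>0$. By adding closed forms supported
in the handles, arrange that $\int_{\alpha_i}\sigma=0$ for all $i$. Let $Q\subset P$
be the union of the collar and the handles.

Take polar coordinates $(r,\theta)$ on $\C$, with $\theta\in[0,2\pi]$ measured
counterclockwise from the positive imaginary axis. Form the flat $P$-bundle over
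$\C-0$ given by $(p,r,2\pi)\sim(\phi(p),r,0)$, and extend it over the origin by
$Q\times\C$. Call the result $\pi\colon E\to\C$. Let $\psi(\theta)$ increase from $0$
to $1$ and be constant outside a short interval just before $2\pi$. For a large
constant $K$, the form
$$\Lambda=\sigma+d(\psi\tau)+Kr^2d\theta$$
is a Liouville form on $E$.

Let $U\subset E$ be the set where $r\leq1$ and the fiber coordinate lies in
$S-\big((-\frac12,0]\times\partial S\big)$, with its corner rounded. The Liouville
field points out of $U$. Along $r=1$ this holds because $K+\psi'\tau>0$, and over the
collar the field is $\partial_s+\frac r2\partial_r$. The restriction of $\Lambda$ to
$\partial U$ is positive on the binding $r=0$, and $d\Lambda$ is positive on the pages
$\theta=\mathrm{const}$. So $\partial U$ is $(Y,\xi)$.

Let $B\subset\C$ be a smooth convex region which contains the disk $r\leq2$ in its
interior, is bounded above, and meets the lower half-plane in
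$[-3,3]\times(-\infty,0]$. Define
$$X=\big(\pi^{-1}(B)-\operatorname{int}U\big)\ \cup\ W\ \cup\
\big((-\infty,0]\times Y_-\big).$$
To glue, we rescale $W$ and $\lambda$ and insert pieces of symplectizations. The last
term, the {\em concave end}, carries the form $e^a\lambda$, where $a\leq0$. It is
absent for a filling. Extend $\Lambda$ over $X$, so that the symplectic form is
$\omega=d\Lambda+\eta$. In the exact case we take $\eta=0$. For a filling, $\eta$ is
closed and supported in the interior of $W$. The part of $X$ over
$\operatorname{Im}z\leq-3$ is the {\em strip end}. We identify it with
$P\times[0,1]\times(-\infty,0]$ by rescaling the base.

Finally, add to $\Lambda$ a term $\psi_1(z)\,\mathcal H\,d(\operatorname{Im}z)$. Here
$\psi_1$ is a bump function supported near the point $3-i\in\partial B$, and
$\mathcal H$ is a small function on $P$ supported near $\alphas$. Close to $\alpha_i$,
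we take $\mathcal H$ to be the pull-back of a Morse function on $\alpha_i$ with two
critical points, one of them $x_i$. With the right sign, parallel transport along
$\partial B$ past $3-i$ carries $\alpha_i$ to the translate of
Subsection~\ref{subsec:Diagrams}. It fixes $x_i$, and in the handle it sweeps
$\alpha_i$ across the thin sectors only.

Transporting $\alpha_i$ counterclockwise along all of $\partial B$ gives a Lagrangian
cylinder $L_i$, on which $\Lambda$ is exact. Over the strip end, $L_i$ is $\alpha_i$ on
the right edge and $\beta_i$ on the left edge. Put $L=\bigcup L_i$.

\subsection{Holomorphic curves}

We use $\omega$-tame almost-complex structures $J$ on $X$ satisfying these conditions.
\begin{itemize}
\item Over the strip end, $J=j_s\oplus i$ for a path $j_s$, $s\in[0,1]$, of complex
structures on $P$. A generic such path can be used to define $\partial$;
see~\cite{Lipshitz} and~\cite[Chapter~5]{LOT}.
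\item The map $\pi$ is holomorphic near $\pi^{-1}(\partial B)$, and $J$ is a product
near $\partial P\times B$.
\item On the concave end, $J$ is a fixed translation-invariant structure which sends
$\partial_a$ to the Reeb field and preserves $\ker\lambda$.
\end{itemize}

For a generator $\y$, let $\mathcal M(\y)$ be the space of embedded $J$-holomorphic
curves $u\colon(F,\partial F)\to(X,L)$ of the following kind. The source $F$ is a
compact Riemann surface with $N$ boundary punctures, at least one on each component.
The punctures are asymptotic to the chords $\y\times[0,1]$ in the strip end. The curve
misses $\partial P\times B$, and $\int u^*\eta=0$. No punctures are allowed at the
concave end.

By the open mapping theorem, such curves avoid a fixed neighborhood of
$\partial P\times B$, and have no interior points over $\partial B$. By the Hopf lemma,
$\pi\circ u$ is strictly monotone along $\partial F$. So $\partial F$ consists of $N$
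arcs, one on each $L_i$, and each is a graph over $\partial B$. With the punctures
filled in, $F$ thus has $|\y|$ boundary circles. Define the {\em weight} of $u$ by
$$w(u)=\frac{|\y|-\chi(F)}2=\sum_{F'}\big(g(F')+b(F')-1\big)\geq0,$$
where $F'$ runs over the components of $F$. Gluing a curve $v$ from $\y$ to $\z$ in
$P\times[0,1]\times\R$ to $u\in\mathcal M(\z)$ lowers the Euler characteristic by
$\delta(v)$. Hence
\begin{equation}
\label{eq:Additive}
w(v\#u)=\tfrac12J_+(v)+w(u).
\end{equation}

Let $F_1$ be the part of $F$ mapped to the strip end, and let $F_0$ be the rest. Since
$\Lambda|_L$ is exact and $\int u^*\eta=0$, Stokes' theorem shows that
\begin{equation}
\label{eq:Energy}
\int_{F_0}u^*\omega+\int_{F_1}u^*d\sigma
\end{equation}
depends only on $\y$. Both integrands are non-negative, so this is an energy bound.

The hypothesis on Reeb orbits is used only in the next lemma.

\begin{lemma}
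\label{lemma:Confined}
In the exact case, there is a constant $a_0$, independent of $J$, such that no curve
of weight less than $k$ meets $(-\infty,a_0]\times Y_-$.
\end{lemma}

\begin{proof}
Suppose that curves $u_n$ of weight less than $k$ go arbitrarily far down the concave
end. For a regular level $a$, let $A_n(a)$ be the integral of $\lambda$ over
$u_n^{-1}(\{a\}\times Y_-)$, oriented as the boundary of the part below it. The
function $A_n$ is non-negative, and its increments are the integrals of
$u_n^*d\lambda\geq0$. Moreover, $e^aA_n(a)$ is the area of the part below level $a$,
which is bounded by~\eqref{eq:Energy}. So $A_n$ is uniformly bounded for $a\leq-1$.

We can therefore choose slabs $[a_n,a_n+3]\times Y_-$, crossed by $u_n$ and with
regular boundary levels, on which $\int u_n^*d\lambda\to0$. Translate them to
$[0,3]\times Y_-$. The parts of the $u_n$ in this slab have bounded genus, and bounded
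area with respect to $da\wedge\lambda+d\lambda$.

Fish's compactness theorem~\cite{Fish} applies to compact holomorphic curves of bounded
area and genus in a compact almost Hermitian manifold, whose boundaries lie in the
boundary of the manifold. It gives a subsequence which converges in the Gromov sense
after an arbitrarily thin collar of the target is removed. In our case $d\lambda$
vanishes on the limit, so its non-constant components are tangent to the span of
$\partial_a$ and the Reeb field. Choose a regular level of the limit which avoids its
nodes and constant components. At this level the limit consists of positive covers of
closed Reeb orbits. The corresponding level sets of the $u_n$ are non-empty and
converge smoothly to these covers.

Fix a large $n$. Let $G$ be a component of the part of the source below this level, and
let $F'$ be the component of the source containing $G$. Projecting to $Y_-$ and making
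a small homotopy near $\partial G$, we see that $g(G)+b(G)-1\geq\kappa(\lambda)$.

Every component of $F'-G$ contains a boundary circle of $F'$. Otherwise its entire
boundary would lie in $-\partial G$, and Stokes' theorem would give it negative area.
Now glue a sphere with $b(F')$ holes to $F'$. The result is a closed surface of genus
$g(F')+b(F')-1$, in which the complement of $G$ is connected. Consequently
$$\kappa(\lambda)\leq g(G)+b(G)-1\leq g(F')+b(F')-1\leq w(u_n)<k.$$
This contradicts the choice of $k$.
\end{proof}

\begin{lemma}
\label{lemma:Compact}
For generic $J$, there are finitely many curves in $\mathcal M(\y)$ of index zero and
weight less than $k$. Those of index one and given weight $w<k$ form a one-manifold.
Its ends correspond to the pairs $(v,u)$ in which $v$ is a curve from $\y$ to some
$\z$ counted by $\partial$, the curve $u\in\mathcal M(\z)$ has index zero, and
$\frac12J_+(v)+w(u)=w$.
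\end{lemma}

\begin{proof}
The curves have bounded topology and energy, and by Lemma~\ref{lemma:Confined} they can
escape only through the strip end. So a sequence of them has a subsequence converging
to a possibly nodal curve, with one level in $X$ and finitely many in
$P\times[0,1]\times\R$; see~\cite{BEHWZ} and~\cite{Lipshitz}.

Call a component of the limit {\em principal} if it has a puncture. In each level, the
principal components together cover the boundary of the base once on each Lagrangian
cylinder. They are therefore embedded near their boundaries and ends. Hence they are
somewhere injective with distinct images, and are regular for generic $J$. Any other
component with boundary lies in a fiber. It is constant, since every component of
$P-\alphas$ meets $\partial P$. A non-constant closed component can occur only for a
filling, and it must meet $W$. It covers a simple curve, whose index is non-negative for
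generic $J$. By the Riemann--Hurwitz formula, its own index $-\chi+2c_1$ is non-negative
too.

In dimension four, the index is $-\chi(F)$ plus a term depending additively on the
homology class. So the index of the sequence is the sum of the indices of the normalized
non-constant components, plus the Euler characteristic lost in smoothing. A node between
non-constant branches is interior, and contributes $2$ to this loss. Consider next a
maximal connected constant subcurve, whose smoothing has genus $g$, attached at $i$
interior points. If it is closed, it contributes $2g+2i-2$. If not, its smoothing has one
boundary circle, attached at exactly one point. (The principal boundary is embedded, and
every boundary circle of $F$ has a puncture.) It then contributes $2g+2i$. By stability,
the contribution is at least $2$ in both cases.

Thus a limit of curves of index at most one has no nodes. Its levels are embedded, since
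by positivity of intersections an interior double point or critical point would force
nearby curves to be singular. Each non-trivial level in $P\times[0,1]\times\R$ has index
at least one. This gives compactness in index zero, and leaves only the stated limits in
index one. The gluing theorem at the chords~\cite[Appendix~A]{Lipshitz}
and~\eqref{eq:Additive} show that each such pair accounts for exactly one end.
\end{proof}

We may now define
$$\epsilon(\y)=\sum_{\substack{u\in\mathcal M(\y)\\ \operatorname{ind}u=0,\ w(u)<k}}
\hbar^{w(u)}\ \in\ \F[\hbar]/\hbar^k.$$
Counting the ends in Lemma~\ref{lemma:Compact} gives $\epsilon\circ\partial=0$.

\begin{lemma}
\label{lemma:Unit}
We have $\epsilon(\x)=1$.
\end{lemma}

\begin{proof}
First use a structure $J_0$ which agrees with $J$ on $W$ and is a product on
$(\text{handles})\times B$. This is compatible with taming because $\mathcal H$ is small.
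Let $u\in\mathcal M(\x)$. If $p$ lies in a handle, outside the closed thin sectors, then
$\{p\}\times B$ is holomorphic and disjoint from $L$. Its intersection number with $u$ is
zero, because $p$ can be moved to $\partial P$ through such points. So $u$ misses it.

Near the puncture at $x_i$, the projection of $u$ to the handle is holomorphic, with
boundary on $\alpha_i$ and $\beta_i$. If it were non-constant, it would cover a wide
sector near $x_i$. So it is constant, and by unique continuation $u$ is the union of the
sections $\{x_i\}\times B$. This curve has weight zero.

Each of these sections is regular of index zero. Indeed, its deformation operator is
$\bar\partial$ on decaying functions $B\to T_{x_i}P$. The boundary values lie in a line
which turns clockwise through a total angle $\pi\varrho$, with $0<\varrho<1$. Identify
$B$ with the upper half-plane. There is a nowhere vanishing holomorphic function with this
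boundary condition which grows like $|z|^{\varrho}$. Dividing by it gives the
$\bar\partial$-problem on a disk with real boundary values and a zero prescribed at one
boundary point. That operator is an isomorphism.

Now join $J_0$ to $J$ by a generic path. Lemma~\ref{lemma:Confined} holds along the path.
No breaking occurs, since no non-trivial non-negative domain starts at $\x$. Nodes are
excluded as before: along the path the principal part has index at least $-1$, and closed
components, having even index, still have non-negative index. So in each weight below $k$,
the index zero curves for $J_0$ and for $J$ are compactly cobordant.
\end{proof}

\ProofOf{Theorems~\ref{intro:Reeb} and~\ref{intro:Fillable}}
Suppose that $\partial\bb\equiv\hbar^j\x$ modulo $\hbar^{j+1}$ for some $j<k$. Applying
$\epsilon$ gives $0\equiv\hbar^j$ modulo $\hbar^{j+1}$, which is false. Hence
$o(S,\phi,\arcs)\geq k$. The open book and the arcs were arbitrary, so $\ord(Y,\xi)\geq k$.
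In the exact case this holds for every integer $k\leq\kappa(\lambda)$, and for a filling it
holds for every $k$.
\qed

\section{Vanishing in the presence of Giroux torsion}
\label{sec:Torsion}

The contact class of a neighborhood of Giroux torsion is known to vanish. By
Lemma~\ref{lemma:Nu}, it is therefore enough to find a diagram for such a neighborhood on
which $\nu\leq3$. No holomorphic curves need to be counted.

In the notation of Subsection~\ref{subsec:Cylinder}, let $S$ be $[-1,5]\times\R/\Z$ with
five holes $H_0,\dots,H_4$. Let $\phi$ consist of one right-handed twist about each of the
seven boundary components, and $m_j$ left-handed twists about $\gamma_j$, where
$$(m_0,\dots,m_5)=(0,1,2,1,2,0).$$
For $1\leq j\leq4$, let $a_j$ be the horizontal arc from $H_{j-1}$ to $H_j$. Let $a_2'$ be
the arc of slope one from $H_1$ to $H_2$. Let $M$ be the contact manifold with convex
boundary given by the partial open book with these five arcs.

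Let $p,q$ be a basis of $\Z^2$, and put
\begin{equation}
\label{eq:Slopes}
(v_0,\dots,v_5)=(p-q,\ p,\ q,\ -p,\ -p-q,\ p).
\end{equation}
These vectors satisfy $v_{j-1}+(m_j-2)v_j+v_{j+1}=0$ for $1\leq j\leq4$.

\begin{lemma}
\label{lemma:Identify}
The manifold $M$ has Giroux torsion, and it embeds in the interior of every contact
manifold with Giroux torsion.
\end{lemma}

\begin{proof}
The five arcs cut $S$ into two annuli, with cores $\gamma_0$ and $\gamma_5$. So $M$ is
obtained from the closed manifold supported by $(S,\phi)$ by removing standard
neighborhoods of the Legendrian realizations of these two curves~\cite{HKMsutured}. We
describe the closed manifold by Lemma~\ref{lemma:Model}, applied to
$\gamma_0,\dots,\gamma_5$.

The Seifert piece containing $H_j$ is a circle bundle over an annulus; call its fiber
$f_j$. On it, $\lambda$ is a multiple of a connection form with nowhere vanishing
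curvature. By Moser's argument on the base and a change of gauge, this form is
$T^2$-invariant, in coordinates which match those on the adjacent thickened tori up to
affine maps. So the region between $T_0$ and $T_5$ is $T^2\times I$ with an invariant
contact form.

In its first homology, $\gamma_{j+1}=\gamma_j-f_j$ and $f_j=f_{j-1}+m_j\gamma_j$. Hence
$\gamma_j=v_j$ in a suitable basis. Between $T_j$ and $T_{j+1}$ we have $\lambda(f_j)>0$,
so the characteristic direction turns from $v_j$ to $v_{j+1}$ through less than $\pi$.
By~\eqref{eq:Slopes}, it turns from $p-q$ to $p$ and then through one further full
revolution.

Each of $T_0$ and $T_5$ bounds a solid torus on its other side. This solid torus is tight,
because $\lambda$ is invariant on it and positive on the fiber. Perturb its boundary to be
convex with two dividing curves. These are longitudes, so the solid torus is a standard
neighborhood of a Legendrian knot isotopic to a Legendrian divide~\cite{Honda}, that is, to
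$\gamma_0$ or $\gamma_5$. Thus $M$ is the region between $T_0$ and $T_5$, with its boundary
made convex by a small perturbation. In particular, it has Giroux torsion.

Any embedded Giroux torsion layer extends to a layer in which the angle of the
characteristic direction runs over $[-\varepsilon,2\pi+\varepsilon]$ for some
$\varepsilon>0$; see~\cite{GHV}. A shear in $SL_2(\Z)$ fixing $p$ brings the direction of
$p-q$ within $\varepsilon$ of that of $p$. This embeds $M$ in the extended layer.
\end{proof}

\begin{lemma}
\label{lemma:Five}
In the diagram of the five arcs, exactly five generators are connected to $\x$ by a
domain. The values of $\nu$ on them are $0,2,2,3,3$.
\end{lemma}

\begin{proof}
Draw a horizontal line just below the arcs $a_j$. The holes cut it into segments
$I_0,\dots,I_5$, where $I_j$ crosses $\gamma_j$. These segments miss all the
$\alpha$-curves. Give a path the weight $v_j$ for each upward crossing of $I_j$, and $-v_j$
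for each downward crossing. By Subsection~\ref{subsec:Cylinder} and the relations among the
$v_j$, every $\beta$-curve has total weight zero.

Label each intersection point by the weight of the path to it along its $\beta$-curve,
starting in the handle. The boundary of a domain has weight zero. So the labels of a
generator connected to $\x$ add up to zero. The points of $\x$ have label zero, and the
labels of all the other intersection points are as follows.
$$\begin{array}{c|ccccc}
 &\alpha_1&\alpha_2&\alpha_2'&\alpha_3&\alpha_4\\ \hline
\beta_1 & &0&0& & \\
\beta_2 &p-q&p& &0& \\
\beta_2'&p-q&\ 0,\ p,\ p+q,\ q\ &p&q& \\
\beta_3 & &p+q&p& &0\\
\beta_4 & & & &q&-p
\end{array}$$
For instance, starting from $H_1$, the curve $\beta_2'$ crosses in turn
$$\alpha_2,\ I_2^{-},\ I_1,\ \alpha_1,\ I_2,\ \alpha_2,\ \alpha_2',\ I_2,\ \alpha_2,\
I_3,\ \alpha_3,\ \alpha_2,\ I_2^{-},$$
where a minus sign marks a downward crossing. Write $z_0,\dots,z_3$ for the points of
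$\beta_2'\cap\alpha_2$ in this order. Write $h,h',h_4$ for the midpoints of $a_2,a_2',a_4$.

Decompose a generator according to the cycles of its permutation. Apart from the points of
$\x$, the possible cycles have the following total labels.
$$\begin{array}{l|l}
h_4&-p\\
\text{the two-cycle on }a_3,a_4&q\\
h,\ h'&p\\
\text{the other four two-cycles}&p\pm q\\
\{\beta_1\cap\alpha_2',\ z_i,\ \beta_2\cap\alpha_1\},\ i=0,\dots,3&p-q,\ 2p-q,\ 2p,\ p\\
\{\beta_3\cap\alpha_2',\ z_i,\ \beta_2\cap\alpha_3\},\ i=0,\dots,3&p,\ 2p,\ 2p+q,\ p+q\\
\text{the two four-cycles}&2p\pm q
\end{array}$$
Only $h_4$ has a negative coefficient of $p$. Only the cycle on $a_3,a_4$ has coefficient
zero, and it cannot occur together with $h_4$. So a generator other than $\x$ with total
label zero consists of $h_4$, one cycle of label $p$, and points of $\x$. That cycle is
$h$, $h'$, or one of
$$e=\{\beta_1\cap\alpha_2',\ z_3,\ \beta_2\cap\alpha_1\},\qquad
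e'=\{\beta_3\cap\alpha_2',\ z_0,\ \beta_2\cap\alpha_3\}.$$
Denote these four generators by $hh_4$, $h'h_4$, $eh_4$ and $e'h_4$.

The eastern loop of $a_2$ and the western loop of $a_4$ bound an embedded annulus with four
convex corners. It is a domain from $hh_4$ to $\x$, so $\nu(hh_4)=2$. Using $a_2'$ in place
of $a_2$ gives $\nu(h'h_4)=2$.

Next, follow this path. Start at $\beta_2\cap\alpha_1$ and go east along $\alpha_1$ to
$x_1$. Follow $\beta_1$ around the north of $H_1$ to $\alpha_2'$, and follow $\alpha_2'$ to
$H_2$ and on to $x_2'$. Come back along $\beta_2'$ to $z_3$, go west along $\alpha_2$ to
$h$, and return along $\beta_2$ to the start. This path bounds an embedded hexagon with
convex corners, which is a domain from $eh_4$ to $hh_4$. By~\eqref{eq:Nu},
$$\nu(eh_4)-\nu(hh_4)=2\cdot\tfrac64-2=1.$$
Since $m_1=m_3$, rotation by $\pi$ about $h$ preserves the configuration formed by
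$a_1,a_2,a_2',a_3$ and their images. It exchanges $e$ with $e'$. So the rotated hexagon
gives $\nu(e'h_4)=3$ as well.
\end{proof}

\ProofOf{Theorem~\ref{intro:Torsion}}
The sutured contact class vanishes in the presence of Giroux torsion (\cite{GHV}; see
also~\cite[Theorem~1.1]{Mathews}). By Lemma~\ref{lemma:Identify}, $\x$ is therefore a
boundary at $\hbar=1$ in our diagram for $M$. Lemmas~\ref{lemma:Nu} and~\ref{lemma:Five}
give $\ord(M)\leq1$. The theorem follows from the embedding in Lemma~\ref{lemma:Identify}
and Inequality~\eqref{eq:JK}.
\qed

\section{Contact structures of every order}
\label{sec:Values}

Fix $k\geq2$. Take the cylinder of Subsection~\ref{subsec:Cylinder} with two holes $H_0$
and $H_1$, and write $\gamma=\gamma_1$. Close its western end by a disk with $k$ holes
$C_1,\dots,C_k$, and its eastern end by a disk with $k$ holes $C_1',\dots,C_k'$. On the
resulting planar surface $S$, let
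$$\phi=R_\gamma^{-2}\,R_{H_0}R_{H_1}\prod_{i=1}^kR_{C_i}^4R_{C_i'}^4.$$
Let $(Y_k,\xi_k)$ be the supported contact manifold. Let $\lambda_k$ be the form given by
Lemma~\ref{lemma:Model} for the single circle $\gamma$.

\begin{prop}
\label{prop:Upper}
We have $c(\xi_k)=0$ and $\ord(Y_k,\xi_k)\leq k$.
\end{prop}

\begin{proof}
Let $a_0$ be the horizontal arc from $H_0$ to $H_1$. Choose further disjoint arcs $a_i$ from
$C_i$ to $H_0$, for $1\leq i\leq k$, so that $N=k+1$. We will find a chain $\bb$ with
$\partial\bb=\hbar^k\x$ in the diagram of these arcs. By Subsection~\ref{subsec:Diagrams},
this equation persists when the arcs are completed to a basis, and both claims follow.

{\em An auxiliary diagram.}
For $i\geq1$, let $\zeta_i$ be a circle parallel and very close to $C_i$. It meets
$\alpha_i$ in one point $w_i$, meets $\beta_i$ in one point $\theta_i$, and misses the other
curves. Let $\zeta_0$ be a small translate of $\beta_0$ meeting it in two points. We place
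one of them, $\theta_0$, in the handle of $a_0$, with $\zeta_0$ turned clockwise from
$\beta_0$ there. Then $\zeta_0$ meets $\alpha_0$ in two points $x_0'$ and $h'$, close to
$x_0$ and to the midpoint of $a_0$. The diagram $(P,\alphas,\zetas)$ has just two generators,
$$\x'=\{x_0',w_1,\dots,w_k\},\qquad\y'=\{h',w_1,\dots,w_k\}.$$

No $\alpha_i$ with $i\geq1$ occurs in the boundary of a domain of this diagram, since $w_i$
is fixed and both sides of $\alpha_i$ abut $\partial P$ in its handle. The remaining curves
cut out only one region disjoint from $\partial P$. This is the region $D$ bounded by the
western loop and $\zeta_1,\dots,\zeta_k$. It is a bigon from $\y'$ to $\x'$ with $k$ disks
removed.

Slide $\zeta_0$ over $\zeta_1,\dots,\zeta_k$ along arcs in $D$, and then isotope it across
the resulting bigon. This produces a diagram without generators. By the invariance of
sutured Floer homology~\cite{Juhasz}, $D$ has index one and an odd number of holomorphic
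representatives. Since $e(D)=\frac12-k$, these have $\delta=2k$.

Put $\Theta=\{\theta_0,\dots,\theta_k\}$. In $(P,\zetas,\betas)$, the only non-trivial
non-negative domains starting at $\Theta$ are the two thin bigons between $\zeta_0$ and
$\beta_0$. Indeed, for $i\geq1$ the curve $\beta_i$ cannot occur in the boundary of a domain,
by the argument just used for $\alpha_i$. Nor can $\zeta_i$, because that boundary has
intersection number zero with $\beta_i$.

{\em Triangles.}
Consider now the triple diagram $(P,\alphas,\zetas,\betas)$. The small triangles with
vertices $x_0',\theta_0,x_0$ and $w_i,\theta_i,x_i$ form a domain from $(\x',\Theta)$ to
$\x$. It has a unique holomorphic representative, for which $\delta=0$. For $i\geq1$, the
points $w_i,\theta_i$ divide $\zeta_i$ into a side of a small triangle and a long arc. One
side of the long arc abuts $C_i$. Let $\ell_i$ be the multiplicity of a domain on its other
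side. The vector $\ell=(\ell_1,\dots,\ell_k)$ is additive. It equals $\mathbf1=(1,\dots,1)$
on $D$, and it vanishes on the thin bigons and on all domains of $(P,\alphas,\betas)$.

We claim that the small triangles form the only non-negative triangular domain starting at
$(\x',\Theta)$ with $\ell=0$. Let $t_i$ be the multiplicity of such a domain in the $i$th
small triangle. For $i\geq1$, let $r_i$ be the multiplicity across its $\zeta_i$-side. The
corner at $w_i$ gives $t_i-r_i=1$, and the corner at $x_i$ gives $t_i\leq1$. So $t_i=1$ and
$r_i=0$.

The handle of $a_0$ is divided into the small triangle, two regions abutting $\partial P$,
and four others. Let $r$ and $l$ be the multiplicities across the $\alpha_0$-side and the
$\zeta_0$-side of the triangle. Let $r'$ and $l'$ be those opposite to it at $x_0$ and
$\theta_0$. The corners at $x_0'$, $\theta_0$ and $x_0$ give
$$t_0-l-r=1,\qquad t_0+l'-l=1,\qquad t_0+r'-r\leq1.$$
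The first two equations force $l'=r=0$ and $t_0=1+l$. The inequality then forces $l=r'=0$.
So the domain has the same boundary as the union of the small triangles, which proves the
claim. The homogeneous versions of these equations show that a non-negative triply periodic
domain with $\ell=0$ is zero. Hence the counts of triangles with fixed $\ell$ are finite.

{\em The chain.}
In the cylindrical formulation~\cite[Section~10]{Lipshitz}, the source $F$ of a holomorphic
triangle $u$ is an $N$-fold branched cover of a disk. So $\delta(u)=N-\chi(F)\geq0$. Define
$$\bb=\sum_\y\sum_u\hbar^{(\delta(u)+N-|\y|)/2}\,\y,$$
where $u$ runs over the embedded holomorphic triangles of index zero from $(\y',\Theta)$ to
$\y$ with $\ell=\mathbf1$. The exponents are non-negative. They are integers, because $F$ has
$|\y|$ boundary circles.

Fix a generator $\z$ and an integer $m$. Consider the ends of the space of index one triangles
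from $(\y',\Theta)$ to $\z$ with $\ell=\mathbf1$ and $\delta=m$. The ends involving the two
thin bigons cancel. The ends involving a curve in $(P,\alphas,\betas)$ count the coefficient of
$\hbar^{(m+N-|\z|)/2}\,\z$ in $\partial\bb$. Each remaining end consists of a representative of
$D$ followed by a triangle from $(\x',\Theta)$ with $\ell=0$. By the claim, the number of these
is odd exactly when $\z=\x$ and $m=2k$. Therefore $\partial\bb=\hbar^k\x$.
\end{proof}

\begin{prop}
\label{prop:Lower}
The manifold $Y_k$ is a rational homology sphere, and $\kappa(\lambda_k)\geq k$.
\end{prop}

\begin{proof}
The torus $T$ over $\gamma$ splits $Y_k$ into Seifert spaces $Z$ and $Z'$, with fibers $f$ and
$f'=f+2\gamma$. Each has as its base a disk with $k$ cone points of order four. In particular,
$T$ is incompressible. In $H_1(Z)$ we have
$$4C_i=f,\qquad\gamma=-f-\textstyle\sum_iC_i.$$
Thus $H_1(Z;\Q)=\Q f$, while $H_1(Z)/\langle f\rangle=(\Z/4\Z)^k$ with basis $C_1,\dots,C_k$.
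The same holds for $Z'$, with $f'$ and $-\gamma$ in place of $f$ and $\gamma$. In
$H_1(Y_k;\Q)$ these relations give both $f'=-f$ and $f'=-(1+\frac k2)f$, so this group vanishes.

Suppose that a connected surface $G$ with $g(G)+b(G)-1<k$ is bounded by positive covers of Reeb
orbits. By Lemma~\ref{lemma:Model}, after a homotopy each boundary circle is of one of two kinds.
A {\em fiber circle} is a positive multiple of a regular or singular fiber in the interior of $Z$
or $Z'$. A {\em torus circle} lies on a parallel copy of $T$ inside $Z$, and its class is a
non-zero combination of $f$ and $f'$ with non-negative real coefficients.

Make the map transverse to $T$. Compress $G$ along those circles of the preimage which are
null-homotopic in $T$, and keep a component with non-empty boundary. This does not increase
$g+b-1$. The remaining {\em cutting circles} divide $G$ into pieces, each mapped to $Z$ or $Z'$.
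All boundary circles of the pieces are essential in $Z$ or $Z'$, so no piece is a disk. Hence
each piece $G_0$ satisfies
$$0\leq-\chi(G_0)\leq-\chi(G)\leq2k-3.$$

Suppose that $G_0$ maps to $Z$. Write the total class in $H_1(T)$ of its torus and cutting
circles in the basis $f,\gamma$, and let $d$ be the coefficient of $\gamma$. The base orbifold
has Euler characteristic $-(3k-4)/4$, and the Milnor--Wood inequality~\cite{Wood} gives
$$|d|\cdot\frac{3k-4}4\leq-\chi(G_0).$$
To see this directly, give the base a hyperbolic metric with a cusp. If $\chi(G_0)<0$,
straighten an ideal triangulation of $G_0$, sending each vertex to a fixed point of its holonomy.
The $-2\chi(G_0)$ triangles each have area at most $\pi$, and they cover the base with degree
$\pm d$. If $G_0$ is an annulus, then $d=0$, since distinct powers of the cusp element are not
conjugate and the non-trivial ones have infinite order.

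As $2k-3<3k-4$, it follows that $|d|<4$. Suppose that $d\neq0$. The boundary of $G_0$ vanishes in
$(\Z/4\Z)^k$, so each of $C_1,\dots,C_k$ is covered by a fiber circle of $G_0$. Since
$g(G)+b(G)\leq k$, the surface $G$ is planar and these $k$ circles form its entire boundary.
Since $d\neq0$, the piece $G_0$ must also have a cutting circle. That circle bounds a disk in $G$,
which contains a disk piece. This is impossible, so $d=0$. The same argument applies to the
pieces in $Z'$, in the basis $f',\gamma$.

Let $z\in H_1(T)$ be the total class of the cutting circles, oriented as boundaries of the pieces
in $Z$. Let $y$ be the total class of the torus circles. We have shown that
$$z+y=nf,\qquad-z=n'f'$$
for some integers $n$ and $n'$. In $H_1(Z;\Q)$, the class $nf$ cancels the fiber circles in $Z$.
So $n\leq0$, with equality only if there are no such circles. The same holds for $n'$ and $Z'$. On
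the other hand, $y=nf+n'f'$ is a non-negative combination of the independent classes $f$ and $f'$.
Hence $n=n'=0$ and $y=0$. So $G$ has neither fiber circles nor torus circles, although its
boundary is non-empty. This contradiction proves the proposition.
\end{proof}

\ProofOf{Theorem~\ref{intro:Values}}
For $k\geq2$, Theorem~\ref{intro:Reeb} and Propositions~\ref{prop:Upper} and~\ref{prop:Lower} give
$c(\xi_k)=0$ and
$$k\leq\kappa(\lambda_k)\leq\ord(Y_k,\xi_k)\leq k.$$

For $k=1$, take the three-torus $\R^3/\Z^3$ with the form
$$\lambda_1=\cos(2\pi nt)\,dx-\sin(2\pi nt)\,dy,$$
for any $n\geq2$. Its closed Reeb orbits are straight, so none is contractible and
$\kappa(\lambda_1)\geq1$. It has Giroux torsion, so its contact class vanishes by~\cite{GHV}, and
its order is at most one by Theorem~\ref{intro:Torsion}. Theorem~\ref{intro:Reeb} again gives
equality.

For $k=0$, take any overtwisted contact structure and any contact form for it. The contact class
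vanishes by~\cite{OS} and the order vanishes by~\cite{KMVW}. Then $\kappa(\lambda_0)=0$ by
Theorem~\ref{intro:Reeb}.
\qed

\begin{thebibliography}{99}

\bibitem{Baldwin} J.~A. Baldwin, {\em Capping off open books and the Ozsv\'ath--Szab\'o contact
invariant}, J. Symplectic Geom. {\bf 11} (2013).

\bibitem{BE} J.~A. Baldwin and J.~B. Etnyre, {\em Admissible transverse surgery does not preserve
tightness}, Math. Ann. {\bf 357} (2013).

\bibitem{BEHWZ} F.~Bourgeois, Y.~Eliashberg, H.~Hofer, K.~Wysocki and E.~Zehnder, {\em Compactness
results in symplectic field theory}, Geom. Topol. {\bf 7} (2003).

\bibitem{CHT} V.~Colin, K.~Honda and Y.~Tian, {\em Applications of higher-dimensional Heegaard
Floer homology to contact topology}, J. Topol. {\bf 17} (2024); arXiv:2006.05701.

\bibitem{Fish} J.~W. Fish, {\em Target-local Gromov compactness}, Geom. Topol. {\bf 15} (2011).

\bibitem{Ghiggini} P.~Ghiggini, {\em Ozsv\'ath--Szab\'o invariants and fillability of contact
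structures}, Math. Z. {\bf 253} (2006).

\bibitem{GHV} P.~Ghiggini, K.~Honda and J.~Van Horn-Morris, {\em The vanishing of the contact
invariant in the presence of torsion}, arXiv:0706.1602.

\bibitem{Hofer} H.~Hofer, {\em Pseudoholomorphic curves in symplectizations with applications to
the Weinstein conjecture in dimension three}, Invent. Math. {\bf 114} (1993).

\bibitem{Honda} K.~Honda, {\em On the classification of tight contact structures I}, Geom. Topol.
{\bf 4} (2000).

\bibitem{HKM} K.~Honda, W.~H. Kazez and G.~Mati\'c, {\em On the contact class in Heegaard Floer
homology}, J. Differential Geom. {\bf 83} (2009).

\bibitem{HKMsutured} K.~Honda, W.~H. Kazez and G.~Mati\'c, {\em The contact invariant in sutured
Floer homology}, Invent. Math. {\bf 176} (2009).

\bibitem{Juhasz} A.~Juh\'asz, {\em Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol.
{\bf 6} (2006).

\bibitem{JK} A.~Juh\'asz and S.~Kang, {\em Spectral order for contact manifolds with convex
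boundary}, Algebr. Geom. Topol. {\bf 18} (2018), 3315--3338.

\bibitem{Klukas} M.~Klukas, {\em Open book decompositions of fiber sums in contact topology},
Algebr. Geom. Topol. {\bf 16} (2016).

\bibitem{KMVW} \c{C}.~Kutluhan, G.~Mati\'c, J.~Van Horn-Morris and A.~Wand, {\em Filtering the
Heegaard Floer contact invariant}, Geom. Topol. {\bf 27} (2023), 2181--2236; arXiv:1603.02673.

\bibitem{KMVWcomputing} \c{C}.~Kutluhan, G.~Mati\'c, J.~Van Horn-Morris and A.~Wand, {\em Computing
Heegaard Floer invariants of closed contact 3-manifolds from open books}, arXiv:2502.02403.

\bibitem{LW} J.~Latschev and C.~Wendl, {\em Algebraic torsion in contact manifolds}, with an
appendix by M.~Hutchings, Geom. Funct. Anal. {\bf 21} (2011).

\bibitem{Lipshitz} R.~Lipshitz, {\em A cylindrical reformulation of Heegaard Floer homology}, Geom.
Topol. {\bf 10} (2006); correction, Geom. Topol. {\bf 18} (2014).

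\bibitem{LOT} R.~Lipshitz, P.~Ozsv\'ath and D.~Thurston, {\em Bordered Heegaard Floer homology},
Mem. Amer. Math. Soc. {\bf 254} (2018).

\bibitem{Mathews} D.~V. Mathews, {\em Sutured TQFT, torsion, and tori}, arXiv:1102.3450.

\bibitem{Orbegozo} M.~Orbegozo Rodriguez, {\em On binding sums of contact manifolds},
arXiv:2409.05612.

\bibitem{OS} P.~Ozsv\'ath and Z.~Szab\'o, {\em Heegaard Floer homology and contact structures},
Duke Math. J. {\bf 129} (2005).

\bibitem{OSgenus} P.~Ozsv\'ath and Z.~Szab\'o, {\em Holomorphic disks and genus bounds}, Geom.
Topol. {\bf 8} (2004).

\bibitem{VHM} J.~Van Horn-Morris, {\em Constructions of open book decompositions}, Ph.D. thesis,
University of Texas at Austin, 2007.

\bibitem{Wendl} C.~Wendl, {\em A hierarchy of local symplectic filling obstructions for contact
3-manifolds}, Duke Math. J. {\bf 162} (2013).

\bibitem{Wood} J.~W. Wood, {\em Bundles with totally disconnected structure group}, Comment. Math.
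Helv. {\bf 46} (1971).

\end{thebibliography}

\end{document}
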